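\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\C{{\mathbb C}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dv}{\operatorname{div}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Anomalous enstrophy dissipation]{Anomalous enstrophy dissipation for periodic flows in the plane with a fixed smooth force}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 76D05, 76F02, 35Q30}
\keywords{Fluid mechanics, inviscid limit, enstrophy cascade}

\begin{abstract}
We construct a force, given by a trigonometric polynomial independent of time and viscosity, for which the two-dimensional Navier-Stokes equations have periodic steady solutions with uniformly bounded velocity and with an enstrophy dissipation rate bounded away from zero as viscosity vanishes. The solutions have a nonzero mean velocity. They carry a constant enstrophy flux through an inertial range, and along subsequences they converge strongly to Euler solutions with a vortex sheet. For a second force we show that the known upper bound of order $\sqrt\nu$ on the energy dissipation rate is attained.
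\end{abstract}

\maketitle

\section{Introduction}\label{intro}
\noindent This paper concerns the forced Navier-Stokes equations in the plane,
\begin{equation*}
(NS)\qquad \partial_t v_\nu+v_\nu\cdot\nabla v_\nu-\nu\Delta v_\nu=-\nabla p_\nu+f,\qquad \dv v_\nu=0,
\end{equation*}
and the corresponding Euler equations,
\begin{equation*}
(E)\qquad \partial_t v+v\cdot\nabla v=-\nabla p+f,\qquad \dv v=0.
\end{equation*}
All fields are $2\pi$-periodic in both variables, and integrals are taken over $\T^2$, where $\T=\R/2\pi\Z$. The force $f$ is smooth, divergence-free, of mean zero, and independent of $\nu$. We write $\omega_\nu=\operatorname{curl}v_\nu$ and $g=\operatorname{curl}f$. Energy and enstrophy are dissipated at the rates
\begin{equation*}
\varepsilon_\nu=\nu\|\omega_\nu\|_{L^2}^2\qquad\text{and}\qquad\chi_\nu=\nu\|\nabla\omega_\nu\|_{L^2}^2.
\end{equation*}

On a finite time interval, the vanishing viscosity limit holds when vorticity is bounded. Chemin proves convergence of the velocity in \cite{Chemin}, and Cozzi removes the assumption that vorticity decays in \cite{C1} and \cite{C2}. Constantin, Drivas and Elgindi prove strong convergence of the vorticity in \cite{CDE}; see \cite{R} and \cite{TZ} for nondecaying flows. Moreover, if the initial enstrophy is finite, then no enstrophy is dissipated in finite time in the limit (see \cite{E} and \cite{LMN}).

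These results give no information at infinite time, and the theory of two-dimensional turbulence of Kraichnan \cite{K} and Batchelor \cite{B2} predicts different behavior there. Its basic hypothesis is that a flow of bounded energy, driven at large scales, can send enstrophy to small scales at a rate which does not vanish with $\nu$. Thus, in a stationary state, $\chi_\nu$ should stay bounded away from zero while $\varepsilon_\nu$ tends to zero. This is the two-dimensional form of the zeroth law of turbulence. Alexakis and Doering \cite{AD} prove the corresponding upper bounds for long time averages. For steady solutions their bounds take the following form.

\begin{theorem}\label{AD}
Every steady solution to $(NS)$ satisfies
\begin{equation}\label{upper}
\chi_\nu\le\|\Delta f\|_{L^2}\|v_\nu\|_{L^2},\qquad \varepsilon_\nu\le\sqrt{\nu\chi_\nu}\,\|v_\nu\|_{L^2}.
\end{equation}
If $-\Delta f=\kappa^2f$, then $\chi_\nu=\kappa^2\varepsilon_\nu\le\nu\kappa^4\|v_\nu\|_{L^2}^2$.
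\end{theorem}

Indeed, $\chi_\nu=\int g\omega_\nu=-\int\Delta f\cdot v_\nu$, $\varepsilon_\nu=\int f\cdot v_\nu$, and $\|\omega_\nu\|_{L^2}^2\le\|v_\nu\|_{L^2}\|\nabla\omega_\nu\|_{L^2}$. At bounded energy, therefore, $\chi_\nu\le C$ and $\varepsilon_\nu\le C\sqrt\nu$. The bound on the energy is an essential part of the problem, since a laminar shear flow has large dissipation simply because its velocity has size $1/\nu$.

To our knowledge, no example was known in which either order is attained with a fixed smooth force. Theorem \ref{AD} excludes forces with a single wavenumber (see also \cite{CFM}). Constantin and Ramos show in \cite{CR} that the long time average of $\chi_\nu$ tends to zero if any fixed linear damping is added to the equations. Flux laws for the enstrophy cascade are derived in \cite{FJMR} and \cite{BCPW}, but under hypotheses on the solutions. The example of enstrophy dissipation in \cite{LMN} has infinite initial enstrophy and is radial, so the nonlinearity plays no role in it. In three dimensions, the examples of anomalous energy dissipation of Bru\`e and De Lellis \cite{BD} use forces which lose smoothness as $\nu$ tends to zero. Internal layers in steady planar flows with smooth forces were observed numerically by Okamoto \cite{O}.

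We prove that anomalous enstrophy dissipation does occur. For a suitable trigonometric polynomial $f$ and for \emph{every} small $\nu$, we find a steady solution to $(NS)$ with $\|v_\nu\|_{L^\infty}\le C$ and $\chi_\nu\ge c>0$ (see Theorem \ref{main}). The velocities form a precompact family in $L^2$, and their limits contain a vortex sheet. Enstrophy flows to high frequencies at a constant rate, while energy flows to low frequencies (see Corollary \ref{flux}). For a second force we find steady solutions which attain both orders in (\ref{upper}) at once (see Theorem \ref{second}). Neither power of $\nu$ in the bounds of \cite{AD} can therefore be improved.

Our solutions have a nonzero mean velocity. In the frame where the mean is zero, the force and the solutions are periodic in time. We make no claim that the solutions are stable or typical, or that they have the $k^{-3}$ spectrum of \cite{K}.

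The construction starts from the Euler flow $(1,\sigma(x))$, driven by the force $(0,\sigma'(x))$. A particle in this flow gains no net vorticity during one period in $x$. Now label the streamlines by $s$, and raise the kinetic energy on each by a small amount $b(s)$. A particle then crosses the force field at a different pace, and on average it gains vorticity at the rate $G_1b+G_2b^2+\cdots$, where $G_1$ and $G_2$ are explicit integrals involving $\sigma$. We choose $\sigma$ with $G_1=0<G_2$, and we add a weak force which varies across the streamlines. As in the Prandtl-Batchelor theory \cite{B1}, the gain on each streamline must be balanced by diffusion. For a multiple $a$ of $b$, the balance reads
\begin{equation}\label{model}
\ell^3a'''=a^2-\overline{a^2}+\cos s+\text{error},
\end{equation}
where $\ell^3$ is proportional to $\nu$ and the bar denotes the mean. The derivative of (\ref{model}) is a steady Burgers equation with fourth order viscosity. Its solutions of mean zero are bounded uniformly in $\ell$, and they must contain a shock. This shock is the vortex sheet, and the dissipation in the shock is the enstrophy dissipation of the fluid. The equation $A'''=A^2-1$ for the shock profile and its Lyapunov function are classical (see Kopell and Howard \cite{KH}). Most of our work goes into bounding the error in (\ref{model}) uniformly in $\nu$.

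Section \ref{defs} contains the function spaces and several technical lemmas. In Section \ref{props} we write the steady equations in coordinates adapted to the streamlines. In Section \ref{results} we state and prove the main results, assuming a lemma which reduces $(NS)$ to an equation in one variable. We prove that lemma in Section \ref{proofkey}.

\section{Some Definitions and Technical Lemmas}\label{defs}
For a function $u(x,s)$ on $\T^2$ we write $\av u$ for its mean in $x$ and $\overline u$ for its mean in $s$. The operators $\partial_x^{-1}$ and $\partial_s^{-1}$ give antiderivatives of mean zero. Functions may be complex-valued unless we call them real. Given parameters $h,\ell\in(0,1]$ and $\mu>0$, we set
\[
\nabla_h=(h\partial_x,\partial_s),\qquad \dv_h=\nabla_h\cdot,\qquad \Delta_h=h^2\partial_x^2+\partial_s^2 .
\]
Constants $C$, and those implied by $O(\cdot)$, are absolute unless we say otherwise. The symbol $O(\cdot)$ refers to the supremum norm $\|\cdot\|_\infty$.

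\begin{definition}
For $u=\sum_{j\in\Z}u_j(s)e^{ijx}$ with continuous $u_j$, let
\begin{gather*}
\|u\|_0=\sum_{j}(1+|j|)\|u_j\|_\infty,\qquad \|u\|_1=\|u\|_0+\ell\|\partial_su\|_0,\\
[u]=\sqrt\mu\,\|\nabla_hu\|_0+\mu\|\nabla_h^2u\|_0 .
\end{gather*}
For $a\in C^3(\T)$, let $\|a\|_*=\sum_{j=0}^3\ell^j\|a^{(j)}\|_\infty$.
\end{definition}

Both $\|\cdot\|_0$ and $\|\cdot\|_1$ are Banach algebra norms, and $\|u\|_\infty+\|\partial_xu\|_\infty\le\|u\|_0$.

Let $\mathcal P=\nabla_h\Delta_h^{-1}\dv_h$ be the projection onto fields of the form $\nabla_h\zeta$ with $\zeta$ periodic. Let $\mathcal Ru$ be the solution $w$ of
\[
(\partial_x-\mu\Delta_h)w=u-\av u,\qquad\av w=0.
\]

\begin{lemma}\label{ops}
The following estimates hold:
\[
\|\mathcal Pu\|_1\le C\|u\|_1,\qquad\|\mathcal Ru\|_0+[\mathcal Ru]\le C\|u\|_0,\qquad[\mathcal Ru]\le C\sqrt\mu\,\|\nabla_hu\|_0 .
\]
\end{lemma}
\begin{proof}
For $z\ne0$ with $\operatorname{Re}z\ge0$, the operator $(z-\partial_s^2)^{-1}$ is convolution on $\R$ with $e^{-\sqrt z|s|}/(2\sqrt z)$. Since $\operatorname{Re}\sqrt z\ge\sqrt{|z|/2}$, we have
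\[
\|\partial_s^m(z-\partial_s^2)^{-1}\phi\|_\infty\le C|z|^{m/2-1}\|\phi\|_\infty
\]
for $m=0,1$, and hence, by the equation, also for $m=2$. We apply this to each Fourier mode $j\neq0$. For $\mathcal P$ we take $z=h^2j^2$. (On the mode $j=0$, $\mathcal P$ deletes the first component and removes the mean of the second.) For $\mathcal R$, which acts as $\mu^{-1}(z-\partial_s^2)^{-1}$ with $z=ij/\mu+h^2j^2$, we use $|z|\ge\max\{1/\mu,h^2j^2\}$. Both operators commute with derivatives, and the three estimates follow.
\end{proof}

We use two fixed point results. The first allows us to avoid estimating differences.

\begin{lemma}\label{holo}
Let $T$ be a holomorphic map from the open ball of radius $4K$ about the origin of a complex Banach space into the closed ball of radius $K$. Then $T$ has a unique fixed point. If $T$ depends holomorphically or continuously on a parameter, then so does the fixed point. If $T$ preserves real functions, then the fixed point is real.
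\end{lemma}
\begin{proof}
By Cauchy's estimate, $\|DT\|\le1/3$ on the smaller ball. The iterates $T^m(0)$ therefore converge to the fixed point, uniformly in the parameter.
\end{proof}

For a bounded subset $S$ of a Banach space, let $\alpha(S)$ be the infimum of those $d$ for which $S$ is covered by finitely many sets of diameter at most $d$. Darbo's theorem \cite{D} states that a continuous map $T$ of a nonempty closed bounded convex set into itself has a fixed point if, for some $k<1$, $\alpha(T(S))\le k\alpha(S)$ for all $S$.

\begin{lemma}\label{darbo}
Let $T$ be a continuous map from the ball $\{\|a\|\le M\}$ of a Banach space into that space, with $\alpha(T(S))\le\frac12\alpha(S)$ for all $S$. Assume that $a\ne\theta T(a)$ whenever $\|a\|=M$ and $0<\theta<1$. Then $T$ has a fixed point.
\end{lemma}
\begin{proof}
The radial retraction onto the ball maps $S$ into the convex hull of $S\cup\{0\}$, so it does not increase $\alpha$. By Darbo's theorem, its composition with $T$ has a fixed point. By the assumption, this is a fixed point of $T$.
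\end{proof}

The next lemma gives the uniform bound for (\ref{model}).

\begin{lemma}\label{apriori}
There is an absolute constant $M\ge4$ with the following property. Let $\ell,\theta\in(0,1]$, and let $a\in C^3(\T)$ be real with $\overline a=0$. If
\[
\ell^3a'''=\theta\bigl(a^2-\overline{a^2}+r\bigr)\qquad\text{and}\qquad\|r\|_\infty\le2,
\]
then $\|a\|_*<M$.
\end{lemma}
\begin{proof}
By the inequality $\|\phi'\|_\infty+\|\phi''\|_\infty\le C(\|\phi\|_\infty+\|\phi'''\|_\infty)$ on $\R$ and a rescaling, it suffices to bound $K=\|a\|_\infty$. Suppose that $K\to\infty$ along a sequence of solutions, with $\ell$, $\theta$ and $r$ allowed to vary. The functions $A_n(t)=K^{-1}a(\ell(\theta K)^{-1/3}t)$ are periodic with mean zero and satisfy
\[
\|A_n\|_\infty=1,\qquad A_n'''=A_n^2-m_n+o(1),\qquad 0\le m_n\le1 .
\]
We may assume that $m_n\to m$. Every sequence of translates of the $A_n$ has a subsequence converging in $C^2_{loc}$ to a solution of
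\begin{equation}\label{KH}
A'''=A^2-m
\end{equation}
which is bounded in $C^3(\R)$.

If $m=0$, then $A''$ is nondecreasing. Since $A$ is bounded, $A''=0$, and hence $A=0$. Centering the translates where $|A_n|=1$ gives a contradiction.

Now let $m>0$, and set $L=A'A''-A^3/3+mA$. Then $L'=(A'')^2$ by (\ref{KH}). If $L$ is constant on an interval, then $A\equiv\pm\sqrt m$ and $L\equiv\pm\frac23m^{3/2}$. The function $L$ is constant on each of the two limit sets of a bounded solution, so these sets consist of equilibria. Hence, along a bounded nonconstant solution, $L$ increases from $-\frac23m^{3/2}$ to $\frac23m^{3/2}$.

Let $L_n$ be the same expression formed with $A_n$. Each $A_n$ has a zero, and translates centered at these zeros have a nonconstant limit. Along a subsequence, $L_n$ is therefore positive on one closed interval of length one and negative on another. By periodicity we can take the second to the right of the first. Moving from the first to the second in unit steps, we find $t_n$ with $L_n(t_n)\ge0\ge L_n(t_n+1)$. A limit of the translates centered at $t_n$ has $L(0)\ge0\ge L(1)$. Thus $L=0$ on $[0,1]$, which is impossible.
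\end{proof}

Finally, we choose the slope of the streamlines. We call $\sigma(x)$ \emph{$\delta$-small} if it is a real trigonometric polynomial with $\av\sigma=0$ and $\sum_{j=0}^3\|\sigma^{(j)}\|_0\le\delta$. We set
\[
G_1=-\Bigl\langle\frac{\sigma''}{1+\sigma^2}\Bigr\rangle,\qquad G_2=\frac32\Bigl\langle\frac{\sigma''}{(1+\sigma^2)^2}\Bigr\rangle,\qquad G_3=\Bigl\langle\frac{\sigma\sigma'''}{(1+\sigma^2)^2}\Bigr\rangle .
\]

\begin{lemma}\label{sigma}
Let $\delta>0$.
\begin{enumerate}
\item[(a)] There is a $\delta$-small $\sigma$ with $G_1=0<G_2$.
\item[(b)] There is a $\delta$-small $\sigma$ of degree at most three with $G_3>0$ and $0<4|G_1|\le\delta\sqrt{G_3}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\sigma=t\phi$ and $t\to0$ we have, with constants depending on $\phi$,
\begin{gather*}
G_1=t^3\av{\phi''\phi^2}+O(t^5),\qquad G_3=-2t^4\av{\phi'''\phi^3}+O(t^6),\\
\tfrac23G_2+2G_1=\av{\sigma''\sigma^4(1+\sigma^2)^{-2}}=t^5\av{\phi''\phi^4}+O(t^7).
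\end{gather*}
For (a), let $\phi=\cos x+r\cos2x+\cos4x$, so that $\av{\phi''\phi^2}=-\frac32r-6r^2$. The implicit function theorem, applied to $t^{-3}G_1$, gives $r=r(t)\to0$ with $G_1=0$. When $r=0$, the Fourier coefficients of $\phi^4$ and of $-\phi''$ are nonnegative, and both are positive at frequency four. Hence $\av{\phi''\phi^4}<0$, and $G_2>0$ for small $t<0$.

For (b), note that $\av{\phi''\phi^2}=-\frac32$ for $\phi=\cos x+\cos2x$, while $\av{\phi'''\phi^3}=-3r+O(r^2)$ for $\phi=\cos x+r\sin3x$. Both expressions are thus nonzero polynomials in the coefficients of $\phi$, and some $\phi$ of mean zero and degree at most three makes both nonzero. Replacing $\phi(x)$ by $\phi(-x)$ if necessary, we have $\av{\phi'''\phi^3}<0$. Now take $t$ small.
\end{proof}

\section{Properties of steady flows without stagnation points}\label{props}
We use the stream function as an independent variable, as in the von Mises transformation. Fix a real trigonometric polynomial $\sigma$ of mean zero, let $\Phi=\partial_x^{-1}\sigma$, and let $1/h$ be a positive integer. Given a real $\zeta\in C^2(\T^2)$ with $|\partial_s\zeta|\le1/2$, we define $s=s(x,y)$ by
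\begin{equation}\label{coord}
y=\Phi(x)+h\bigl(s+\zeta(x,s)\bigr).
\end{equation}
We set $\xi=(\xi_1,\xi_2)=\nabla_h\zeta$ and
\[
q=\sigma+\xi_1,\quad\tau=1+\xi_2,\quad H=\frac{1+q^2}{2\tau^2},\quad
\mathsf A=\begin{pmatrix}\tau&-q\\-q&(1+q^2)/\tau\end{pmatrix}.
\]
The velocity with stream function $hs(x,y)$ is
\begin{equation}\label{vel}
v=\tau^{-1}(1,q).
\end{equation}
It is divergence-free, $2\pi$-periodic in $x$ and $2\pi h$-periodic in $y$. Its mean is $e_1$, and $H=|v|^2/2$.

Below, $\nabla$ and $\Delta$ refer to the variables $(x,y)$, while $\partial_x$ is taken at fixed $s$. Thus $\nabla=(\partial_x-q(h\tau)^{-1}\partial_s,\ (h\tau)^{-1}\partial_s)$, and the mean in $y$ of a function $\phi(x,s)$ is $\overline{\tau\phi}$. With $\omega=\operatorname{curl}v$, the chain rule gives
\begin{equation}\label{chain}
\begin{gathered}
h\omega=h\partial_x(q/\tau)-\partial_sH,\qquad\tau v\cdot\nabla\phi=\partial_x\phi,\\
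h^2\tau|\nabla\phi|^2=\mathsf A\nabla_h\phi\cdot\nabla_h\phi,\\
h^2\tau\Delta\phi=\dv_h(\mathsf A\nabla_h\phi)=\mathsf A:\nabla_h^2\phi-h\tau\omega\,\partial_s\phi .
\end{gathered}
\end{equation}
For the last equality we used $\Delta s=-\omega/h$.

We look for a vorticity of the form $\sigma'(x)+w(x,s)-b'(s)/h$ with $\av w=0$. Let $\mu=\nu/h^2$. Given functions $b(s)$ and $k(x,s)$ and a number $\gamma$, we consider the following system for $\xi=\nabla_h\zeta$ and $w$:
\begin{equation}\label{system}
\dv_hN=hw-b',\qquad w=\mathcal R(\sigma''\xi_2+F),
\end{equation}
where
\begin{align*}
N&=(N_1,N_2)=\Bigl(\frac q\tau-\sigma,\ \frac{1+\sigma^2}2-H\Bigr),\\
F&=\tau k+\gamma\partial_sw+\mu\Bigl((\mathsf A-I):\nabla_h^2+\tau(b'-h\sigma'-hw)\partial_s\Bigr)\Bigl(w-\frac{b'}h\Bigr).
\end{align*}
To a solution of (\ref{system}) we associate the function
\begin{equation}\label{Z}
Z(s)=\av{\sigma''\xi_2+F}-\frac\gamma hb''-\frac\mu hb'''.
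\end{equation}
These formulas also make sense for complex data. We always normalize $\zeta$ to have mean zero.

\begin{lemma}\label{equiv}
Assume that $f$ is $2\pi h$-periodic in $y$. Let $\zeta,w\in C^2$, $b\in C^3$ and $\gamma$ be real, with $|\xi_2|\le1/2$, and suppose that (\ref{system}) holds with $k=g-\sigma''+\nu\sigma'''$, where $g$ is evaluated at the point given by (\ref{coord}). Then $\omega=\sigma'+w-b'/h$, and
\begin{equation}\label{resid}
\tau\bigl(g+\nu\Delta\omega-(v-\gamma he_2)\cdot\nabla\omega\bigr)=Z(s).
\end{equation}
Moreover $\overline Z=0$. If $Z=0$, then $v-\gamma he_2$ is a smooth steady solution to $(NS)$.
\end{lemma}
\begin{proof}
By (\ref{chain}), $\dv_hN=h(\omega-\sigma')$, which gives the formula for $\omega$. Since $\Delta\sigma'=\sigma'''$, (\ref{chain}) also shows that the left side of (\ref{resid}) equals
\[
\sigma''\xi_2+F-(\partial_x-\mu\Delta_h)w-\frac\gamma hb''-\frac\mu hb'''.
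\]
This is $Z$, by the definition of $\mathcal R$. The expression multiplying $\tau$ in (\ref{resid}) has mean zero in $(x,y)$, so $\overline Z=0$.

If $Z=0$, then $u=v-\gamma he_2$ solves the steady vorticity equation, and it is smooth by elliptic regularity. The field $u\cdot\nabla u-\nu\Delta u-f$ has zero curl and zero mean, so it is the gradient of a periodic function.
\end{proof}

We record two identities for later use. Since $\overline{\xi_2}=0$ and $1/\tau=1-\xi_2+\xi_2^2/\tau$, every solution of (\ref{system}) satisfies
\begin{equation}\label{means}
\partial_x\overline{N_1}=\overline w,\qquad\overline{N_1}=\overline{\xi_1}-\overline{\xi_1\xi_2}+\overline{q\xi_2^2/\tau}.
\end{equation}

\section{Statement and Proof of the Main Results}\label{results}
\noindent Our main theorem is the following.

\begin{theorem}\label{main}
There exist a divergence-free trigonometric polynomial $f$ of mean zero and positive constants $c$, $C$ and $\nu_0$ such that, for every $\nu\in(0,\nu_0]$, $(NS)$ has a smooth steady solution $v_\nu$ with mean $e_1$ satisfying
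\begin{equation}\label{mainest}
\|v_\nu-e_1\|_{L^\infty}\le\tfrac12,\qquad c\le\nu\|\nabla\omega_\nu\|_{L^2}^2\le C.
\end{equation}
Every sequence $\nu\to0$ has a subsequence along which $v_\nu$ converges, in $L^p$ for all $p<\infty$, to a steady weak solution to $(E)$. Each such limit has a jump discontinuity across a streamline.
\end{theorem}

To describe the transfer between scales, let $S_\kappa$ be the projection onto frequencies of length at most $\kappa$, and fix $\kappa_f$ with $S_{\kappa_f}f=f$. The fluxes of enstrophy and energy to frequencies above $\kappa$ are
\[
\Pi^{\omega}_\nu(\kappa)=\int(v_\nu\cdot\nabla\omega_\nu)\,S_\kappa\omega_\nu,\qquad\Pi^v_\nu(\kappa)=\int(v_\nu\cdot\nabla v_\nu)\cdot S_\kappa v_\nu .
\]

\begin{cor}\label{flux}
For the solutions in Theorem \ref{main} there is a constant $C$, depending only on $f$, such that for all $\kappa\ge\kappa_f$,
\[
|\Pi^\omega_\nu(\kappa)-\chi_\nu|\le C\nu\kappa^4,\qquad|\Pi^v_\nu(\kappa)|\le C\sqrt\nu .
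\]
In addition,
\[
\Bigl|\int_0^{\kappa_f}2\kappa\,\Pi^v_\nu(\kappa)\,d\kappa+\chi_\nu\Bigr|\le C\sqrt\nu .
\]
\end{cor}

Thus the enstrophy flux is positive and asymptotically constant for $\kappa_f\le\kappa\ll\nu^{-1/4}$, and there is a nonvanishing inverse flux of energy within the band of forced frequencies.

\begin{proof}
The steady equations give
\[
\Pi^\omega_\nu(\kappa)=\int\omega_\nu S_\kappa g-\nu\|\nabla S_\kappa\omega_\nu\|_{L^2}^2,\qquad\Pi^v_\nu(\kappa)=\int v_\nu\cdot S_\kappa f-\nu\|S_\kappa\omega_\nu\|_{L^2}^2.
\]
The first two estimates follow from (\ref{upper}) and the bound on $v_\nu$. For the third we also use $\int_0^{\kappa_f}2\kappa S_\kappa f\,d\kappa=\kappa_f^2f+\Delta f$.
\end{proof}

Our second theorem shows that the order of the bound on $\varepsilon_\nu$ is also sharp.

\begin{theorem}\label{second}
There exist a force $f=(0,\sigma'(x))$, with $\sigma$ a trigonometric polynomial of degree at most three, a constant $c>0$, and a sequence $\nu\to0$ along which $(NS)$ has smooth steady solutions with
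\[
\|v_\nu-e_1\|_{L^\infty}\le\tfrac12,\qquad\nu\|\nabla\omega_\nu\|_{L^2}^2\ge c,\qquad\nu\|\omega_\nu\|_{L^2}^2\ge c\sqrt\nu .
\]
No weak limit point of this sequence is a solution to $(E)$.
\end{theorem}

\begin{remark}
In Theorem \ref{main}, the field $v_\nu(x+t,y)-e_1$ has mean zero and solves $(NS)$ with the time-periodic force $f(x+t,y)$, which is still independent of $\nu$. It has the same dissipation rates as $v_\nu$ at all times.
\end{remark}

Both theorems rest on the next lemma, which we prove in Section \ref{proofkey}.

\begin{lemma}\label{key}
There is an absolute constant $\delta_0\in(0,1)$ with the following property. Let $h,\ell\in(0,1]$ and $\mu>0$, and assume that
\begin{equation}\label{params}
0<\rho\le B\le\delta\le\delta_0,\qquad\sqrt\mu\,B\le\ell\rho .
\end{equation}
Let $\sigma$ be $\delta$-small. For all complex data $(b,k,\gamma)$ with $b\in C^3(\T)$, $\overline b=0$ and
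\begin{equation}\label{data}
\begin{gathered}
\|b\|_\infty+\ell\|b'\|_\infty<B,\qquad\frac\mu h\bigl(\|b'''\|_\infty+\ell^{-1}\|b''\|_\infty\bigr)<\rho,\\
\|k\|_0<\rho,\qquad|\gamma|<\delta\sqrt\mu,
\end{gathered}
\end{equation}
the system (\ref{system}) has a solution with $\zeta,w\in C^2$ and $|\xi_2|\le1/2$. It depends holomorphically on the data and continuously on $\mu$, and it is real for real data. It satisfies
\begin{gather}
\|\xi\|_1+\|w\|_0\le CB,\qquad[w]\le C\rho,\qquad\|\zeta\|_0\le C\Bigl(B+\frac{B^2+\rho}h\Bigr),\label{k1}\\
\|\partial_sq\|_\infty+\|\partial_s(H-b)\|_\infty\le ChB,\label{k2}\\
\xi_2=-\frac b{1+\sigma^2}+\frac32\,\frac{b^2-\overline{b^2}}{(1+\sigma^2)^2}+O(hB+B^3+B\rho),\label{k3}\\
Z=G_1b+G_2\bigl(b^2-\overline{b^2}\bigr)+\av k-\frac\gamma hb''-\frac\mu hb'''+O(hB+B^3+\delta\rho).\label{k4}
\end{gather}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
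\emph{Step 1: the force.} Let $M$ be as in Lemma \ref{apriori}, and set
\[
s_1=M^{-2},\qquad c_1=\tfrac14(1-\cos s_1),\qquad J=[s_1,2\pi-s_1].
\]
We choose, in this order, a small absolute constant $\delta$, a function $\sigma$ as in Lemma \ref{sigma}(a), and a large integer $n$. We let
\[
\beta=n^{-2},\qquad h=n^{-3}.
\]
Truncating the Fourier series of $e^{-i\Phi/h}$, we find a trigonometric polynomial $Q(x)$ with $\|Qe^{i\Phi/h}-1\|_0\le1/n$. We let $f$ be the divergence-free field of mean zero with curl
\begin{equation}\label{force}
g(x,y)=\sigma''(x)+G_2\beta^2\operatorname{Re}\bigl(Q(x)e^{iy/h}\bigr).
\end{equation}
None of these choices depends on $\nu$. For small $\nu$ we define $\ell$ by
\begin{equation}\label{ell}
\nu=G_2\beta h^3\ell^3,\qquad\text{so that}\qquad\mu/h=G_2\beta\ell^3 .
\end{equation}

\emph{Step 2: reduction to (\ref{model}).} We apply Lemma \ref{key} with
\[
B=2M\beta,\qquad\rho=2MG_2\beta^2,\qquad\gamma=0,\qquad b=\beta a,
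\]
where $\overline a=0$ and $\|a\|_*<2M$. Condition (\ref{params}) holds for large $n$ and small $\nu$, because $\sqrt\mu/\ell\to0$ as $\nu\to0$. Condition (\ref{data}) holds whenever $\|k\|_0<\rho$. By (\ref{k1}), $\|\zeta\|_0\le C/n$.

To use Lemma \ref{equiv}, we need
\[
k=\nu\sigma'''+\tfrac12G_2\beta^2\bigl(Q_+e^{i(s+\zeta)}+Q_-e^{-i(s+\zeta)}\bigr),
\]
where $Q_+=Qe^{i\Phi/h}$ and $Q_-$ is its complex conjugate. The right side is holomorphic in $(k,a)$. For small $\nu$ it differs from $G_2\beta^2\cos s$ by at most $CG_2\beta^2/n$ in the norm $\|\cdot\|_0$, so its norm is at most $2G_2\beta^2\le\rho/4$. Lemma \ref{holo} gives a solution $k$, holomorphic in $a$ and real for real $a$. Since $G_1=0$, (\ref{k4}) becomes
\[
Z=G_2\beta^2\bigl(a^2-\overline{a^2}+\cos s-\ell^3a'''+e(a)\bigr),
\]
where $e$ is holomorphic with values in $C(\T)$, and
\[
\|e(a)\|_\infty\le C\delta+\frac C{nG_2}\le c_1
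\]
by our choice of $\delta$ and $n$. By Cauchy's estimate, $e$ has Lipschitz constant at most $c_1/M\le1/2$ on $\{\|a\|_*\le M\}$. For real $a$, Lemma \ref{equiv} gives $\overline{e(a)}=0$.

\emph{Step 3: existence.} For real $a$ of mean zero with $\|a\|_*\le M$, define
\[
T(a)=\ell^{-3}\partial_s^{-3}\bigl(a^2-\overline{a^2}+\cos s+e(a)\bigr).
\]
The map $a\mapsto a^2-\overline{a^2}$ is compact from $C^3(\T)$ to $C(\T)$. Also, $\|\ell^{-3}\partial_s^{-3}u\|_*$ is the sum of $\|u\|_\infty$ and the norms of three compact operators applied to $u$, so $\ell^{-3}\partial_s^{-3}$ does not increase $\alpha$. Therefore $\alpha(T(S))\le\frac12\alpha(S)$. By Lemmas \ref{darbo} and \ref{apriori}, $T$ has a fixed point. It satisfies
\begin{equation}\label{ode}
\ell^3a'''=a^2-\overline{a^2}+\cos s+e,\qquad\|e\|_\infty\le c_1,\qquad\|a\|_*\le M.
\end{equation}
Then $Z=0$, and by Lemma \ref{equiv} the field (\ref{vel}) is a steady solution $v_\nu$ to $(NS)$. We have $\|v_\nu-e_1\|_{L^\infty}\le C\delta\le1/2$, and the upper bound on $\chi_\nu$ follows from (\ref{upper}).

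For the rest of the proof, $c$ and $C$ may depend on $f$, but not on $\nu$.

\emph{Step 4: dissipation.} We integrate (\ref{ode}) against a fixed smooth probability density supported where $\cos s\ge1-c_1/2$. The left side tends to zero with $\ell$. Since $a^2\ge0$, we get $\overline{a^2}\ge1-2c_1$ for small $\nu$. On $J$ we have $\cos s\le1-4c_1$, and so
\begin{equation}\label{ineq}
\ell^3a'''\le a^2-c_1\qquad\text{on }J.
\end{equation}
Because $\overline a=0$ and $|a|\le M$,
\[
\Bigl|\int_Ja\Bigr|\le2s_1M=\frac2M,\qquad\int_J|a|\ge\frac1M\bigl(2\pi\overline{a^2}-2s_1M^2\bigr)\ge\frac3M .
\]
Hence the positive and negative parts of $a$ satisfy
\begin{equation}\label{signs}
\int_Ja_+\ge\frac1{2M},\qquad\int_Ja_-\ge\frac1{2M}.
\end{equation}
In particular $a$ has a zero in $J$. Since $|a'|\le M/\ell$, there is an interval $I\subset J$ of length $c\ell$ on which $a^2\le c_1/2$. By (\ref{ineq}), $a'''\le-c_1/(2\ell^3)$ on $I$, and therefore $\int_I(a'')^2\ge c\ell^{-3}$. Now $\av{\omega_\nu}=-\beta a'/h$, so Jensen's inequality and (\ref{ell}) give
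\[
\nu\|\nabla\omega_\nu\|_{L^2}^2\ge c\nu\iint|\partial_s\omega_\nu|^2\,dx\,ds\ge c\nu\int(a'')^2\,ds\ge c\nu\ell^{-3}\ge c .
\]
This proves (\ref{mainest}).

\emph{Step 5: the limit.} Let $P=H-\beta a$. By (\ref{k1}) and (\ref{k2}), the functions $\zeta$, $q$ and $P$ are bounded and Lipschitz in $(x,s)$, uniformly in $\nu$. Moreover, $q=\sigma+O(\beta)$ and $2P=1+\sigma^2+O(\beta)$, with absolute constants. For $|z|\le M$ define
\[
\mathcal G(s,z)=\Bigl\langle g\,\Bigl(\frac{1+q^2}{2P+2\beta z}\Bigr)^{1/2}\Bigr\rangle .
\]
Then $\mathcal G$ is uniformly Lipschitz, $\av{\tau g}=\mathcal G(s,a(s))$, and
\begin{equation}\label{convex}
\partial_z^2\mathcal G=\beta^2\bigl(2G_2+O(\beta)\bigr)\ge G_2\beta^2,
\end{equation}
provided $n$ was chosen large enough.

We average (\ref{resid}) in $x$ and use (\ref{chain}). This gives
\[
\mathcal G(s,a(s))=j'(s),\qquad j=-\mu\av{(\mathsf A\nabla_h\omega_\nu)_2}.
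\]
By (\ref{mainest}), $\|j\|_{L^2}^2\le C\nu\le C\ell^3$. Also $\|j''\|_\infty\le C/\ell$, since $|a'|\le M/\ell$. From the identity $\int(j')^4=-3\int j(j')^2j''$ and the Cauchy-Schwarz inequality,
\[
\int\mathcal G(s,a(s))^4\,ds\le9\|j''\|_\infty^2\|j\|_{L^2}^2\le C\ell .
\]
Set $\Theta(s,z)=\int_0^z\mathcal G(s,z')^4\,dz'$. The derivative of $\Theta(s,a(s))$ is bounded by $C+M\ell^{-1}\mathcal G(s,a(s))^4$, so $\Theta(s,a(s))$ has uniformly bounded variation.

Given a sequence $\nu\to0$, we pass to a subsequence along which $\zeta$, $q$, $P$, $\mathcal G$ and $\Theta$ converge uniformly and, by Helly's theorem, $\Theta(s,a(s))$ converges pointwise to a function of bounded variation. By (\ref{convex}), the limit of $\mathcal G(s,\cdot)$ has at most two zeros. The limit of $\Theta$ is therefore continuous and strictly increasing in $z$. It follows that $a$ converges pointwise to a function $a_0$ which has one-sided limits at every point.

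As a function of $(x,s)$, the velocity
\begin{equation}\label{vformula}
v_\nu=\Bigl(\frac{2P+2\beta a}{1+q^2}\Bigr)^{1/2}(1,q)
\end{equation}
thus converges pointwise and boundedly. The changes of variables (\ref{coord}) are uniformly bi-Lipschitz and converge uniformly. Hence $v_\nu$ converges in $L^p(\T^2)$ for all $p<\infty$, and the limit is a steady weak solution to $(E)$.

Passing to the limit in (\ref{ineq}) in the sense of distributions gives $a_0^2\ge c_1$ almost everywhere on $J$. By (\ref{signs}), $a_0$ takes each sign on a subset of $J$ of positive measure. Its one-sided limits must therefore differ at some interior point of $J$. By (\ref{vformula}), the limiting velocity jumps across the corresponding streamline.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
We choose, in this order, a small absolute constant $\delta$, a function $\sigma$ as in Lemma \ref{sigma}(b), and a small $\beta>0$. Now $g=\sigma''$. For each large integer $1/h$ we look for a solution with
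\[
\nu=\Lambda h^4,\qquad G_3/2\le\Lambda\le2G_3 .
\]
Let $\eta=\Lambda h/G_1$. The unknown is $X=(u,r,\lambda)$, where $r,\lambda\in\C$ and $u\in C^3(\T)$ has no Fourier modes of order $0$ or $\pm1$. We use the norm
\[
\|X\|=\|u\|_\infty+\|u'\|_\infty+\|u''\|_\infty+|\eta|\|u'''\|_\infty+|r|+|\lambda|.
\]
We set $a=\cos s+u$ and apply Lemma \ref{key} with $\ell=1$, $\mu=\Lambda h^2$, and
\[
B=4\beta,\quad\rho=2|G_1|\beta,\quad b=\beta a,\quad k=\nu\sigma''',\quad\gamma=-hG_1(1+r).
\]
For $\|X\|<1$ and small $h$, (\ref{params}) and (\ref{data}) hold; the bound on $\gamma$ follows from $4|G_1|\le\delta\sqrt{G_3}$. By (\ref{k4}),
\[
Z=G_1\beta\bigl(a+(1+r)a''-\eta a'''+e(X)\bigr),
\]
where $e$ is holomorphic and $\|e\|_\infty\le C\delta$ if $\beta$, and then $h$, are small.

We first solve $Z-\overline Z=G_1\beta\lambda a'$, that is,
\[
u+u''-\eta u'''-r\cos s+\lambda\sin s=\eta\sin s-ru''+\lambda u'-e+\overline e .
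\]
The left side defines an isomorphism onto the continuous functions of mean zero, and its inverse is bounded by an absolute constant. Indeed, $r$ and $\lambda$ are Fourier coefficients of the right side. If $u+u''-\eta u'''=\phi$, then $\|u\|_\infty\le C\|\phi\|_\infty$, because $|1-j^2+i\eta j^3|\ge j^2-1$ for $|j|\ge2$. Finally, $u''=(1-\eta\partial_s)^{-1}(\phi-u)$, and $(1-\eta\partial_s)^{-1}$ has norm one on $C(\T)$.

The right side is bounded by $C(\delta+\|X\|^2)$. Lemma \ref{holo} gives a real solution with $\|X\|\le C\delta$, depending continuously on $\Lambda$. By Lemma \ref{equiv}, $Z=G_1\beta\lambda a'$.

We now choose $\Lambda$ so that $\lambda=0$. Let $\operatorname{Av}$ denote the mean in $(x,y)$. Multiplying (\ref{resid}) by $\omega$ and averaging in $(x,s)$, we obtain
\begin{equation}\label{balance}
\operatorname{Av}(g\omega)-\nu\operatorname{Av}|\nabla\omega|^2=-G_1\beta^2h^{-1}\lambda\,\overline{(a')^2}.
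\end{equation}
By (\ref{k1}), $\sqrt\mu\,|\nabla_hw|\le C|G_1|\beta\le C\delta\sqrt\Lambda\,\beta$. Thus, for small $h$, $\sqrt\mu\,\nabla_h\omega=\sqrt\Lambda\,\beta\,((0,\cos s)+O(\delta))$, and (\ref{chain}) gives
\begin{equation}\label{diss}
\nu\operatorname{Av}|\nabla\omega|^2=\Lambda\beta^2\bigl(\tfrac12+O(\delta)\bigr).
\end{equation}

The mean in $y$ of $v$ is $(1,\overline q)$, so the mean in $y$ of $\omega$ is $\partial_x\overline q$. Averaging (\ref{resid}) in $s$ gives $\partial_x\overline w=\nu\partial_x^3\overline q$. By (\ref{means}), $\overline{N_1}-\nu\partial_x\overline q$ is then constant. By (\ref{k2}) we have $\overline{\xi_1\xi_2}=O(h)$, and (\ref{means}) and (\ref{k3}) yield
\[
\overline{\xi_1}=\text{constant}-\frac{\beta^2\,\overline{a^2}\,\sigma}{(1+\sigma^2)^2}+O(\beta^3+h).
\]
Since $\av{\sigma'''\sigma}=0$, it follows that, for small $\beta$ and $h$,
\begin{equation}\label{inj}
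\begin{split}
\operatorname{Av}(g\omega)=-\av{\sigma'''\,\overline q}&=G_3\beta^2\,\overline{a^2}+O(\beta^3+h)\\
&=G_3\beta^2\bigl(\tfrac12+O(\delta)\bigr).
\end{split}
\end{equation}
By (\ref{balance}), (\ref{diss}) and (\ref{inj}), $\lambda$ has opposite signs at $\Lambda=G_3/2$ and $\Lambda=2G_3$. It vanishes at some $\Lambda$ between them, and then $v_\nu=v-\gamma he_2$ is a steady solution to $(NS)$.

We have $\|v_\nu-e_1\|_{L^\infty}\le C\delta\le1/2$, and (\ref{diss}) gives the lower bound on $\chi_\nu$. Since $\av\omega=-\beta a'/h$, we also have $\nu\|\omega_\nu\|_{L^2}^2\ge c\nu h^{-2}\ge c\sqrt\nu$, with $c$ independent of $h$.

Finally, $v_\nu$ is bounded and $2\pi h$-periodic in $y$, and $\gamma h\to0$. Every weak limit point therefore has the form $(1,V(x))$, and $\av{\sigma'''V}<0$ by (\ref{inj}). If this field solved $(E)$, then we would have $V'=\sigma'$, and hence $\av{\sigma'''V}=0$.
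\end{proof}

\section{Proof of Lemma \ref{key}}\label{proofkey}
We solve (\ref{system}) in the Banach space of pairs $(\xi,w)$ with $\mathcal P\xi=\xi$ and $\av w=0$, equipped with the norm
\[
\|(\xi,w)\|=B^{-1}\bigl(\|\xi\|_1+\|w\|_0\bigr)+\rho^{-1}[w].
\]
Every such $\xi$ equals $\nabla_h\zeta$ for a unique $\zeta$ of mean zero, and $\zeta$ and $w$ belong to $C^2$. In particular,
\begin{equation}\label{curlfree}
h\partial_x\xi_2=\partial_s\xi_1 .
\end{equation}
With $N$ and $F$ computed from $(\xi,w)$, we define $T(\xi,w)=(\hat\xi,\hat w)$ by
\begin{align*}
\hat w&=\mathcal R(\sigma''\xi_2+F),\\
\hat\xi&=\mathcal P\Bigl(\xi-N+\bigl(\partial_x^{-1}\overline{\hat w},\ h\partial_s^{-1}(\hat w-\overline{\hat w})-b\bigr)\Bigr).
\end{align*}
Applying $\dv_h$ to the second formula shows that a fixed point of $T$ solves (\ref{system}).

Let $\|(\xi,w)\|<4K$, where $K\ge1$ will be fixed below, and assume that $K^2\delta\le1/100$. The constants in the following estimates do not depend on $K$. We have $\|\xi\|_1\le4K\delta\le1/25$, so we may expand $1/\tau$ in a power series in our Banach algebras. The part of $N$ which is linear in $\xi$ is $(\xi_1-\sigma\xi_2,\ (1+\sigma^2)\xi_2-\sigma\xi_1)$. Therefore
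\begin{equation}\label{Nest}
\|N-\xi\|_1\le CK^2\delta B,\qquad\|\mathsf A-I\|_0\le CK\delta,
\end{equation}
and
\[
\|\tau(b'-h\sigma'-hw)\|_0\le CK\delta/\ell .
\]
By (\ref{params}), $\sqrt\mu\le\ell$. Together with (\ref{data}), this gives
\[
\mu\bigl\|\nabla_h^2(w-b'/h)\bigr\|_0+\frac\mu\ell\bigl\|\partial_s(w-b'/h)\bigr\|_0\le CK\rho .
\]
Also $\|\xi_2k\|_0+\|\gamma\partial_sw\|_0\le CK\delta\rho$. Combining these bounds, we find that
\begin{equation}\label{Fest}
\|F-k\|_0\le CK^2\delta\rho,\qquad\|F\|_0\le C\rho .
\end{equation}

The term $\sigma''\xi_2$ may be much larger than $\rho$, but it is more regular than $F$. By (\ref{curlfree}) and (\ref{params}),
\[
\|\sigma''\xi_2\|_0\le CK\delta B,\qquad\sqrt\mu\,\|\nabla_h(\sigma''\xi_2)\|_0\le CK\delta\,\frac{\sqrt\mu\,B}\ell\le CK\delta\rho .
\]
We apply the last two estimates of Lemma \ref{ops} to $\sigma''\xi_2$, and the second to $F$. This yields $\|\hat w\|_0\le CB$ and $[\hat w]\le C\rho$. The first estimate of Lemma \ref{ops} and (\ref{Nest}) then give
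\[
\|\hat\xi\|_1\le C\bigl(K^2\delta B+\|\hat w\|_0+B\bigr)\le CB .
\]
Thus $\|T(\xi,w)\|\le C_*$ for an absolute constant $C_*\ge1$. We fix $K=C_*$ and $\delta_0\le(10K)^{-2}$.

The map $T$ is holomorphic in $(\xi,w)$ and in the data, and it preserves real functions when the data are real. It is continuous in $\mu$, by Lemma \ref{ops} and the identity $\mathcal R_\mu-\mathcal R_{\mu'}=(\mu-\mu')\mathcal R_\mu\Delta_h\mathcal R_{\mu'}$. Lemma \ref{holo} now gives the solution, its dependence on the parameters, and the first two estimates in (\ref{k1}).

We next estimate $\zeta$. Since $\overline{\xi_2}=0$, we have $\overline w=\mathcal R\overline F$, and so $\|\overline w\|_0\le C\rho$. Because $\av{\xi_1}=0$, (\ref{means}) implies that
\begin{equation}\label{xibar}
\|\overline{\xi_1}\|_0\le C(B^2+\rho).
\end{equation}
The last estimate in (\ref{k1}) follows from the formula $\zeta=\partial_s^{-1}\xi_2+h^{-1}\partial_x^{-1}\overline{\xi_1}$.

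By (\ref{curlfree}) and the first equation in (\ref{system}),
\[
\partial_sq=h\partial_x\xi_2,\qquad\partial_s(H-b)=h(\partial_xN_1-w).
\]
The norm $\|\cdot\|_0$ controls one derivative in $x$, so both right sides are $O(hB)$. This proves (\ref{k2}).

To prove (\ref{k3}), let $E=hB+B^3+B\rho$. By (\ref{k2}),
\[
H=\overline H+b+O(hB),\qquad q=\overline q+O(hB),
\]
and by (\ref{xibar}), $\overline q=\sigma+O(B^2+\rho)$. Hence
\[
\tau^{-2}=\frac{2H}{1+q^2}=1+\theta(x)+\frac{2b}{1+\sigma^2}+O(E),
\]
where $1+\theta=2\overline H/(1+\overline q^{\,2})$ depends only on $x$. Since $\overline b=0$ and $\overline{\tau^{-2}}=1+O(B^2)$, averaging in $s$ shows that $\theta=O(B^2+E)$. Decreasing $\delta_0$ if necessary, we may expand the power $-1/2$ to get
\[
\xi_2=\tau-1=-\frac{\theta(x)}2-\frac b{1+\sigma^2}+\frac32\,\frac{b^2}{(1+\sigma^2)^2}+O(E).
\]
Subtracting the mean in $s$ from both sides gives (\ref{k3}).

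Finally, we multiply (\ref{k3}) by $\sigma''$ and average in $x$. By the definitions of $G_1$ and $G_2$,
\[
\av{\sigma''\xi_2}=G_1b+G_2\bigl(b^2-\overline{b^2}\bigr)+O(E).
\]
By (\ref{Fest}), $\av F=\av k+O(\delta\rho)$. We substitute both formulas in (\ref{Z}) and use $B\rho\le\delta\rho$. This gives (\ref{k4}) and proves Lemma \ref{key}. \qed

\begin{thebibliography}{99}
\bibitem{AD} A. Alexakis and C. R. Doering, \emph{Energy and enstrophy dissipation in steady state 2d turbulence}, Phys. Lett. A 359 (2006), 652--657.
\bibitem{B1} G. K. Batchelor, \emph{On steady laminar flow with closed streamlines at large Reynolds number}, J. Fluid Mech. 1 (1956), 177--190.
\bibitem{B2} G. K. Batchelor, \emph{Computation of the energy spectrum in homogeneous two-dimensional turbulence}, Phys. Fluids 12 (1969), Suppl. II, 233--239.
\bibitem{BCPW} J. Bedrossian, M. Coti Zelati, S. Punshon-Smith and F. Weber, \emph{Sufficient conditions for dual cascade flux laws in the stochastic 2d Navier-Stokes equations}, Arch. Ration. Mech. Anal. 237 (2020), 103--145.
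\bibitem{BD} E. Bru\`e and C. De Lellis, \emph{Anomalous dissipation for the forced 3D Navier-Stokes equations}, Comm. Math. Phys. 400 (2023), 1507--1533.
\bibitem{Chemin} J.-Y. Chemin, \emph{A remark on the inviscid limit for two-dimensional incompressible fluids}, Comm. Partial Differential Equations 21 (1996), 1771--1779.
\bibitem{CDE} P. Constantin, T. D. Drivas and T. M. Elgindi, \emph{Inviscid limit of vorticity distributions in the Yudovich class}, Comm. Pure Appl. Math. 75 (2022), 60--82.
\bibitem{CFM} P. Constantin, C. Foias and O. P. Manley, \emph{Effects of the forcing function spectrum on the energy spectrum in 2-D turbulence}, Phys. Fluids 6 (1994), 427--429.
\bibitem{CR} P. Constantin and F. Ramos, \emph{Inviscid limit for damped and driven incompressible Navier-Stokes equations in $\R^2$}, Comm. Math. Phys. 275 (2007), 529--551.
\bibitem{C1} E. Cozzi, \emph{A finite time result for vanishing viscosity in the plane with nondecaying vorticity}, arXiv:0809.1249.
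\bibitem{C2} E. Cozzi, \emph{Vanishing viscosity in the plane for nondecaying velocity and vorticity, II}, Pacific J. Math. 270 (2014), 335--350.
\bibitem{D} G. Darbo, \emph{Punti uniti in trasformazioni a codominio non compatto}, Rend. Sem. Mat. Univ. Padova 24 (1955), 84--92.
\bibitem{E} G. L. Eyink, \emph{Dissipation in turbulent solutions of 2D Euler equations}, Nonlinearity 14 (2001), 787--802.
\bibitem{FJMR} C. Foias, M. S. Jolly, O. P. Manley and R. Rosa, \emph{Statistical estimates for the Navier-Stokes equations and the Kraichnan theory of 2-D fully developed turbulence}, J. Stat. Phys. 108 (2002), 591--645.
\bibitem{KH} N. Kopell and L. N. Howard, \emph{Bifurcations and trajectories joining critical points}, Adv. Math. 18 (1975), 306--358.
\bibitem{K} R. H. Kraichnan, \emph{Inertial ranges in two-dimensional turbulence}, Phys. Fluids 10 (1967), 1417--1423.
\bibitem{LMN} M. C. Lopes Filho, A. L. Mazzucato and H. J. Nussenzveig Lopes, \emph{Weak solutions, renormalized solutions and enstrophy defects in 2D turbulence}, Arch. Ration. Mech. Anal. 179 (2006), 353--387.
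\bibitem{O} H. Okamoto, \emph{Nearly singular two-dimensional Kolmogorov flows for large Reynolds numbers}, J. Dynam. Differential Equations 8 (1996), 203--220.
\bibitem{R} Z. Radke, \emph{The inviscid limit in uniformly local Yudovich spaces}, arXiv:2610.13898.
\bibitem{TZ} H. Tai and X. Zheng, \emph{A sharp criterion for strong vorticity convergence in the inviscid limit for nondecaying planar flows}, arXiv:2610.18102.
\end{thebibliography}

\end{document}
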